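# Coverings of the $n$–sphere branched over non-singular submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize, for every $n\ge 4$, the closed oriented smooth manifolds $M$ which cover $S^n$ with a smooth submanifold as branching set. Such a covering exists as soon as it is given on a tubular neighborhood of a codimension two submanifold of $M$, and the stable framing it induces extends over the rest of $M$. The proof first produces a covering with additional ramification along small spheres, and then removes all the crossings of the branching set without changing $M$. The first step also shows that, if an immersed branching set is allowed, the only obstruction lies in the stable tangent bundle.

**AMS Classification.** Primary 57M12; Secondary 57R42.

**Keywords.** Branched coverings, non-singular branching sets, h–principle.

## 1 Introduction

Alexander [1] showed that every closed orientable PL $n$–manifold is a branched covering of $S^n$. His branching set is a skeleton of a simplex. We are concerned with the problem of deciding when it can be replaced by a submanifold.

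We work in the smooth category. Let $W$ be a compact oriented $n$–manifold. A map $p\colon W\to S^n$ is a *branched immersion* if around each point it has the form $(z,x)\mapsto(z^k,x)$ in oriented charts with values in $\mathbb C\times\mathbb R^{n-2}$, with $k=1$ near $\partial W$. The points of *index* $k\ge2$ form the *ramification set* $R_p$. This is a closed codimension two submanifold, which $p$ immerses onto the *branching set* $B_p$. If $W$ is closed, $p$ is a *branched covering*. We call $p$ *non-singular* if $B_p$ is a submanifold, and *simple non-singular* if moreover $p$ embeds $R_p$ and has index $2$ along it.

For a Euclidean plane bundle $\nu$, orientable or not, let $\nu^k$ be the plane bundle obtained by multiplying all rotation angles by $k$. The fiberwise power $z\mapsto z^k$ maps $\nu$ to $\nu^k$. As usual, we put $p$ in normal form: on a tubular neighborhood of each component of $R_p$ it is this power map followed by an immersion. To do so, one pulls back a tubular neighborhood of $p|R_p$ and replaces the normal component of $p$ by its leading term. In the non-singular case we use a single Euclidean tubular neighborhood of $B_p$ for all the components.

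Every closed oriented 3–manifold is a simple non-singular covering of $S^3$, by Hilden [8], U. Hirsch [11] and Montesinos [14]. In dimension 4, Piergallini [16] obtained branching surfaces with nodes, and Iori and Piergallini [12] removed the nodes. In higher dimensions there are obstructions, discovered by Berstein and Edmonds [2] and developed by Brand [3, 4]. The work of Hilden and Little [9], Stong [18] and Nagy [15] describes non-singular coverings up to cobordism. It does not decide whether a given manifold occurs.

Fix the standard stable framing of $S^n$. A branched immersion pulls it back to a stable framing off the ramification set. Let $R\subset M$ be a closed codimension two submanifold, possibly empty, disconnected or non-orientable, and let $U$ be a compact tubular neighborhood of it. By a *germ* along $R$ we mean a branched immersion $g\colon U\to S^n$ with $R_g=R$, where $U$ may be shrunk at will. The germ is *admissible* if the stable framing it induces near $\partial U$ extends over $M-\operatorname{Int}U$.

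Any branched covering restricts to an admissible germ. Our main result is the converse.

**Theorem 1.** *A closed connected oriented manifold $M$ of dimension $n\ge4$ is a non-singular branched covering of $S^n$ if and only if it carries a non-singular admissible germ. It is a simple non-singular covering if and only if it carries a simple non-singular admissible germ.*

Nothing is assumed on the complement of $U$ except for the stable framing. In particular, no monodromy is given.

If the branching set may cross itself, the criterion becomes purely homotopy theoretic. Assign an index $k\ge2$ to each component of $R$, and let $\pi\colon U\to \bar U$ be the corresponding power map onto the disk bundle of $\nu^k$. Gluing $\pi^*T\bar U$ to $T(M-\operatorname{Int}U)$ by $d\pi$ gives a vector bundle $T_RM$ over $M$. The difference $T_RM-TM$ is induced, through the Pontryagin–Thom collapse, by a universal class $\xi$ on the wedge $\bigvee_{k\ge2}MO(2)$ (cf [3, 4]).

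**Theorem 2.** *A manifold $M$ as above is a branched covering of $S^n$, with immersed branching set, if and only if $T_RM$ is stably trivial for some $R$ and some choice of indices. Equivalently, the stable normal bundle of $M$ is induced from $\xi$.*

Section 2 extends an admissible germ to a covering. It combines the immersion theory of Smale and Hirsch with Alexander's device of replacing a negatively mapped cell by its complement. The construction is modelled on the folding and wrinkling technique of Eliashberg and Mishachev [5, 6] (see also [7]). Section 3 adapts the cobordism by which Iori and Piergallini cancel a pair of nodes. The new point is that the two crossing branches can be treated separately, each with its own spare sheets, so that everything takes place near the ramification set. In Section 4 the spare sheets are supplied by splitting ramification of high index. This allows an induction in which only two branches are considered at a time.

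## 2 Ramification along spheres

Let $p\colon W\to S^n$ be a branched immersion, let $C\subset\operatorname{Int}W-R_p$ be an $(n-1)$–disk embedded by $p$, and let $\kappa\ge2$. Cut $W$ along $C$, cut $\kappa-1$ copies of $S^n$ along $p(C)$, and reglue the banks cyclically. We call this *grafting* along $C$.

Grafting amounts to a connected sum with the $\kappa$–fold cyclic covering of $S^n$ branched over the unknotted sphere $p(\partial C)$. Since this covering is the standard sphere, the manifold $W$ is unchanged. The ramification set gains one sphere, with index $\kappa$ and trivial normal bundle.

We use the following facts from immersion theory [17, 10, 7].

- Suppose that an $n$–manifold $X$ is obtained from a codimension zero submanifold $X_0$, possibly empty, by attaching handles of index less than $n$. Then a fiberwise isomorphism $TX\to TS^n$ which is the differential of an immersion near $X_0$ is homotopic, relative to $X_0$, to the differential of an immersion.
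- Two immersions $S^{n-1}\to S^n$ are regularly homotopic if their differentials are homotopic through fiberwise monomorphisms.

**Lemma 1.** *Let $g$ be an admissible germ along $R\subset M$ and let $\varepsilon>0$. There is $m\ge0$ with the following property. For every $\kappa\ge2$ there is a branched covering $p\colon M\to S^n$, equal to $g$ near $R$, such that $R_p$ is the disjoint union of $R$ and $m$ spheres. Each sphere has index $\kappa$ and trivial normal bundle, and is embedded by $p$ with image of diameter less than $\varepsilon$.*

It will be essential that $m$ does not depend on $\kappa$.

*Proof.* Shrink $U$ so that $g(U)\subset\mathbb R^n\subset S^n$, and extend $g$ to a map $f\colon M\to\mathbb R^n$. Put $M_0=M-\operatorname{Int}U$ and choose a ball $D\subset\operatorname{Int}M_0$. As $M_0$ is connected, $M_0-\operatorname{Int}D$ is built on a collar of $\partial U$ with handles of index less than $n$. Hence the given stable framing reduces there to a framing, equal to the one induced by $dg$ near $\partial U$.

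The obstruction to extending this framing over $D$ lies in the kernel of $\pi_{n-1}SO(n)\to\pi_{n-1}SO$, which is generated by the class of $TS^n$. We cancel it by adding to $f$, inside $D$, a map to $S^n$ of suitable degree. We obtain an orientation preserving fiberwise isomorphism $TM_0\to TS^n$ which equals $dg$ near $\partial U$.

Put $W=M-\operatorname{Int}D$ and $Y=\partial W$. By the first fact above, $g$ extends to a branched immersion $p_0\colon W\to S^n$ with ramification set $R$, whose differential along $Y$ extends over $D$ as a fiberwise isomorphism. By the second fact, $p_0|Y$ is regularly homotopic to $e|Y$, where $e\colon D\to S^n$ is an orientation preserving embedding. We shall follow this regular homotopy by branched immersions of $W$.

Let $c\colon Y\times(-1,1)\to S^n$ be an orientation preserving immersion, the second coordinate pointing out of $W$. For a function $u\colon Y\to(-1,1)$ put $h_u(y)=c(y,u(y))$. If a branched immersion of $W$ has boundary values $h_u$, then a thin collar of $Y$ is identified with $\{u-2\eta\le t\le u\}$ in such a way that the map equals $c$ there. We can pass from $h_u$ to $h_{u'}$ by two kinds of moves.

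*Raising.* If $u'\ge u$, we add the region $\{u\le t\le u'\}$ to the collar and map it by $c$.

*Lowering.* Suppose that $u'\le u$ and that $u-u'$ is supported in the interior of a disk $E\subset Y$. Suppose also that $c$ embeds a neighborhood of $\{y\in E,\ u'\le t\le u\}$, with image of diameter less than $\varepsilon$. Take $\eta$ small and graft with index $\kappa$ along the graph of $u-\eta$ over $E$. Now the whole region
$$\{y\in\operatorname{Int}E,\ \ u'-2\eta<t\le u\}$$
lifts to the grafted manifold. The part above the cut lifts to the old collar, and the part below it lifts to one of the new copies of $S^n$. We delete the lifted points with $t>u'$. This only pushes the boundary inward along vertical segments, and leaves the new ramification sphere in the interior.

Both moves preserve $W$ up to a diffeomorphism which is the identity on $Y$. By a partition of unity, any two functions $u$ are joined by finitely many moves. Moreover, every immersion $C^1$–close to $h_0$ has the form $h_u$ after a reparametrization isotopic to the identity, and such a reparametrization extends over a collar.

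By compactness of the regular homotopy, finitely many moves and reparametrizations lead from $p_0|Y$ to $e|Y$. They depend only on the regular homotopy and on $\varepsilon$. Let $m$ be the number of lowering moves. We perform all the moves with the given $\kappa$ and glue in $e$, adjusting collars along $Y$. ∎

*Proof of Theorem 2.* For a branched covering $p$ with ramification set $R$, we have $T_RM\cong p^*TS^n$, which is stably trivial.

Conversely, choose a positive stable trivialization of $T_RM$. Over the $(n-2)$–manifold $R$ it reduces to a trivialization of $T\bar U|R$. Up to homotopy, this is induced by an immersion $\iota\colon\bar U\to\mathbb R^n$. Then $\iota\circ\pi$ is an admissible germ, and Lemma 1 applies. The last sentence of the theorem follows by transversality. ∎

## 3 Cancellation of nodes in a bidisk

Let $\Delta$ be a closed 2–disk. A *two-point covering* is a branched covering of $\Delta$ by a disk, having exactly two ramification points, with distinct images. If their indices are $k$ and $l$, then the degree is $k+l-1$. So the monodromy group is generated by a $k$–cycle and an $l$–cycle with exactly one symbol in common.

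This group contains the alternating group. Indeed, consider a block containing the common symbol and another one. It is preserved by the cycle which fixes the latter, so it contains the support of that cycle, and then it is preserved by the other cycle too. Thus the group is primitive. The commutator of the two cycles is a 3–cycle, and Jordan's theorem applies.

Consider two-point coverings $\varphi_i\colon D_i\to\Delta$, for $i=1,\dots,s$, branched over $a$ and $a_i$, where $a,a_1,\dots,a_s$ are distinct. Consider also a two-point covering $\psi\colon D_0\to\Delta$ branched over $b$ and $b'$, with both indices equal to $\kappa$. Put
$$P_0=\Delta\times D_0,\qquad P_i=D_i\times\Delta,\qquad P=P_0\sqcup P_1\sqcup\dots\sqcup P_s .$$
Define $q\colon P\to\Delta\times\Delta$ as $\mathrm{id}\times\psi$ on $P_0$ and as $\varphi_i\times\mathrm{id}$ on $P_i$. The branching surface of $q$ has a pair of nodes $(c,b),(c,b')$ for each $c\in\{a,a_1,\dots,a_s\}$.

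We frame the ramification disks of $q$ by local complex coordinates on the disks $D_i$, with one exception: for the disk of $P_0$ lying over $b'$ we use the conjugate coordinate.

**Lemma 2.** *There is a branched covering $q'\colon P\to\Delta\times\Delta$, equal to $q$ near $\partial P$, with embedded branching surface and with the following properties.*

1. *On each $P_i$ the indices of $q'$ are among those of $q$, and $q'$ embeds the ramification surface.*
2. *For $i\ge1$ the two boundary circles of this surface lie in distinct components. All closed components are spheres.*
3. *The images of the surfaces in different $P_i$ are disjoint, except that $P_1,\dots,P_s$ share the component bounded by $\{a\}\times\partial\Delta$.*
4. *The framing along the boundary extends to a normal framing of the whole ramification surface.*

*Proof.* For each pair of nodes we attach a 1–handle and a 2–handle to the top of $(\Delta\times\Delta)\times[0,1]$, and extend $q\times\mathrm{id}$ over them. By general position the constructions for different pairs can be made disjointly. So we describe just one of them.

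*The 1–handle.* Let $N$ and $N'$ be small bidisks around $(c,b)$ and $(c,b')$. Attach a 1–handle $N\times[0,1]$ along them, identifying $N$ with $N'$ by $\theta(z,w)=(z,\bar w)$ in centred coordinates.

For $i\ge1$ we lift $\theta$ to $P_i$ using the identity of $D_i$. In $P_0$ we lift it to the ramified components over $N$ and $N'$, and we match the $\kappa-1$ unramified components by an arbitrary bijection. The covering then extends over the handle as a product. Upstairs there is one 1–handle for each component of $q^{-1}(N)$.

*The attaching loop.* Take a base point next to $N$. If $P_i$ has a ramification point over $(c,b)$, let $O_i$ be the set of sheets which meet there. We claim that there is a loop $\lambda$ in the new top boundary, missing the branching set and running once over the handle, whose monodromy on the sheets of each $P_i$ satisfies:

> $(*)$ If $P_i$ is unramified over $(c,b)$, it is the identity. Otherwise it is a single cycle, whose support consists of all the sheets of $O_i$ but one, together with exactly one sheet outside $O_i$.

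The part of $\lambda$ in $\Delta\times\Delta$ is a pair of paths, one in each factor, and these can be chosen independently.

For $i\ge1$ the monodromy is that of $\varphi_i$ along the first path, which is a loop. If $c=a$, we take the meridian of $a$ conjugated by the product of the meridians of $a_1,\dots,a_s$. If $c=a_j$, we take the meridian of $a_j$ conjugated by that of $a$. Since the two cycles of $\varphi_i$ share exactly one symbol, $(*)$ holds in both cases.

On $P_0$ we can obtain any permutation. In fact, changing the second path multiplies the monodromy by any element of the group of $\psi$. This group contains the alternating group, and it is symmetric if $\kappa=2$. If $\kappa>2$, we can also change the parity by changing the bijection of the unramified components. This proves the claim.

*The 2–handle.* Attach $D^2\times D^3$ along $\lambda$ with any framing. Extend the covering of $\partial D^2$ to a covering of $D^2$ by disks, using one ramification point for each non-trivial cycle, with distinct images for these points. Multiply by the identity of $D^3$. Upstairs there is one 2–handle for each cycle of the monodromy of $\lambda$, including the fixed sheets.

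*Cancellation.* Downstairs the two handles cancel. Upstairs, if $P_i$ is unramified over the node, the handles cancel sheet by sheet.

Otherwise, the 2–handle of the non-trivial cycle runs exactly once over the 1–handle of its sheet outside $O_i$. No other 2–handle runs over that 1–handle, so we cancel this pair. Each remaining 1–handle is crossed exactly once, by the 2–handle of a fixed sheet, and this 2–handle crosses nothing else. For the 1–handle of $O_i$ this holds because $O_i$ contains exactly one fixed sheet. Thus all the handles cancel.

Both cobordisms are therefore products, relative to a neighborhood of their vertical boundaries. Restricting to the top, we get $q'\colon P\to\Delta\times\Delta$.

In its branching surface, the four small disks through each pair of nodes are replaced by two disjoint tubes. One tube adds a handle to $\{c\}\times\Delta$, and the other joins $\Delta\times\{b\}$ to $\Delta\times\{b'\}$. In addition, each non-trivial cycle in $(*)$ gives a sphere, over which only $P_i$ is ramified, with index $|O_i|$. This proves that the surface is embedded and satisfies (1), (2) and (3).

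For (4), orient the original branching disks according to their framings. Then $\theta$ reverses the orientation of both disks through the node, so the orientations extend over the tubes. Each component of the new branching surface is now an oriented embedded surface in a 4–ball, whose boundary is empty or a zero-framed unlink. Hence its relative normal Euler number is zero. This number is the index times the relative Euler number of the component above it. So the latter is zero too, and the framing extends. ∎

## 4 Elimination of crossings

Let $p\colon M\to S^n$ be a branched covering. A *family of level $\ell\ge0$* is a union $A$ of components of $R_p$ which has trivial normal bundle and index $2^\ell+1$, and is embedded by $p$. On a thin tubular neighborhood of $A$, the map $p$ is the product of $p|A$ and a power map, onto an embedded tubular neighborhood $p(A)\times\Delta$. A small isotopy of $p(A)$ can be realized by changing $p$ only inside this neighborhood. We need two further operations.

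**Splitting.** *A family of level $\ell\ge1$ can be replaced by a family of level $\ell-1$.*

Put $\kappa=2^{\ell-1}+1$, so that the index is $2\kappa-1$. For small $\delta>0$, the polynomial
$$(2\kappa-1)\int_0^z(t^2-\delta^2)^{\kappa-1}\,dt$$
is close to $z^{2\kappa-1}$. It has two critical points, both of index $\kappa$, with distinct values. Patched with $z^{2\kappa-1}$ near the boundary, it gives a two-point covering. We substitute this for the power map in every normal disk. The new family consists of two parallel copies of $A$.

**Merging.** *Two disjoint families $A_1,A_2$ of level $\ell\ge1$ can be replaced by a single family of level $\ell-1$.*

Make their images transverse, and let $\Sigma$ be the intersection. Let $z$ and $w$ be the fiber coordinates of the tubular neighborhoods of $p(A_1)$ and $p(A_2)$. The map $(z,w)$ is a submersion near the closed manifold $\Sigma$. So, for thin neighborhoods, their intersection is a product $\Sigma\times\Delta\times\Delta$ whose last two coordinates are $z$ and $w$.

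Split both families. Near $A_1$ the covering is now pulled back through $z$ from a two-point covering, and near $A_2$ it is pulled back through $w$. Hence the part of these two neighborhoods which lies over $\Sigma\times\Delta\times\Delta$ is a copy of $\Sigma\times P$, mapped by $\mathrm{id}\times q$, where $q$ is as in Section 3 with $s=1$. We replace $\mathrm{id}\times q$ by $\mathrm{id}\times q'$ and leave $p$ unchanged on the rest of $M$. Other ramification components may pass over the same region of $S^n$, but they lie in other parts of $M$ and play no role.

By Lemma 2, the ramification set in the two neighborhoods is now embedded by $p$ and has index $2^{\ell-1}+1$. To trivialize its normal bundle, use the given framings on both copies of $A_1$ and on the first copy of $A_2$, and the conjugate framing on the second copy of $A_2$. By (4), these framings extend across $\Sigma\times P$. So we have a family of level $\ell-1$.

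Both operations change $p$ only in arbitrarily thin neighborhoods of the families. The image of each new component stays arbitrarily close to the image of a single old component.

*Proof of Theorem 1.* Necessity was observed in the introduction. Let $g\colon U\to S^n$ be a non-singular admissible germ along $R$, and put $B=g(R)$. Then $R\to B$ is an ordinary covering over each component of $B$.

*Step 1: normal directions along $B$.* We choose finitely many closed disks $E_\alpha\subset B$, with smaller concentric open disks $E'_\alpha$ which cover $B$. Let $E_{\alpha i}$, for $i=1,\dots,s_\alpha$, be the lifts of $E_\alpha$ to $R$. We also choose unit normal fields $v_{\alpha i}$ to $B$ along $E_\alpha$ such that:

- for fixed $\alpha$, they are constant in an orthonormal trivialization over $E_\alpha$;
- at any point of $B$, all the fields defined there are distinct.

To find them, take metric balls of radii $3\rho$ and $2\rho$ around the points of a maximal $\rho$–separated set. Trivialize the normal bundle by radial parallel transport for a metric connection. As $\rho\to0$, the number of balls meeting a given one stays bounded, and the oscillation of the transition functions tends to zero. So the constant fields can be chosen one at a time, each avoiding a bounded number of short arcs of the circle.

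Fix $\varepsilon>0$ such that every subset of $B$ of diameter less than $\varepsilon$ lies in some $E'_\alpha$.

*Step 2: crossings between the spheres.* Take $m$ from Lemma 1. If $m=0$ we are done. Otherwise apply the lemma with $\kappa=2^{m+1}+1$, so that each sphere is a family of level $m+1$. Merge the spheres one after another, first splitting each new one down to the current level.

We obtain a covering which equals $g$ near $R$ and has ramification set $R\sqcup A$. Here $A$ is a single family of level 2, whose components have images of diameter less than $\varepsilon$. If $R$ is empty, two splittings finish the proof. Otherwise, make $p(A)$ transverse to $B$, and shrink $U$ so that $p=g$ on it.

*Step 3: spare sheets along $R$.* Each component $\Sigma$ of $B\cap p(A)$ lies in some $E'_\alpha$, which we fix. Let $z$ be the normal coordinate of $B$ over $E_\alpha$, and $w$ that of $p(A)$. Choose $r>0$ and the tube $p(A)\times\Delta$ small. Then the sets $\{|z|\le3r,\ w\in\Delta\}$ near the various $\Sigma$ are disjoint products of $\Sigma$ with a bidisk, and they contain all the points of $B$ in the tube. Split $A$ inside this tube, so that it has level 1 and index 3.

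The sets
$$C_{\alpha i}=\{\,t\,v_{\alpha i}(x):x\in E_\alpha,\ r\le t\le2r\,\},$$
with corners rounded, are pairwise disjoint $(n-1)$–disks in $S^n-B$. Lift $C_{\alpha i}$ to the part of $U$ over $E_{\alpha i}$, and graft along the lift with index 3. The new spheres form a family $T$ of level 1, whose image misses $B$. The disks determine a framing of $T$, which over $E'_\alpha$ is constant in the coordinate $z$ along $\partial C_{\alpha i}$.

*Step 4: crossings with $B$.* Given $\Sigma\subset E'_\alpha$, let $\Delta'$ be a thin disk neighborhood, in the $z$–plane, of the union of the segments from $0$ to $rv_{\alpha i}$, for $i=1,\dots,s_\alpha$. We take it so thin that the box $\Sigma\times\Delta'\times\Delta$ misses all the $C_{\beta j}$ with $\beta\ne\alpha$, and meets each $C_{\alpha i}$ only near its inner edge.

Consider the component over this box which meets $E_{\alpha i}$. It is pulled back through $z$ from a power map over $\Delta'$, with two more sheets joined along a slit from $rv_{\alpha i}$ to $\partial\Delta'$. This is a two-point covering, branched over $a=0$ and $a_i=rv_{\alpha i}$. The component which meets $A$ is pulled back through $w$ from a two-point covering with both indices 3.

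Together, these components contain all the ramification over the box. They form a copy of $\Sigma\times P$ mapped by $\mathrm{id}\times q$, with $s=s_\alpha$. We replace $q$ by $q'$, and do so for every $\Sigma$.

Let $R'$, $A'$ and $T'$ be the submanifolds obtained from $R$, $A$ and $T$. They remain disjoint by (2) of Lemma 2. We add each new component $\Sigma\times S^2$ to $A'$ if its index is 3, and to $R'$ otherwise. By Lemma 2, $p(R')$ is a submanifold disjoint from $p(A'\cup T')$, and $A'$ and $T'$ are families of level 1.

Finally, merge $A'$ and $T'$, using neighborhoods so thin that their images miss $p(R')$. The result is a family of level 0, that is, an embedded one of index 2. The covering is now non-singular. If $g$ is simple, then every $s_\alpha$ equals 1, and $R'$ is embedded with index 2. So in that case the covering is simple. ∎

## 5 Final remarks

The empty germ is admissible exactly when $M$ is stably parallelizable. Hence every closed stably parallelizable manifold of dimension at least 4 is a simple covering of the sphere branched over an orientable submanifold. This includes all homotopy spheres and all compact connected Lie groups of those dimensions.

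Germs can also be multiplied. Suppose that $X^k$ is a non-singular covering of $S^k$, and that $Q$ is a closed connected manifold such that $\mathbb R^k\times Q$ embeds in $S^n$ with codimension zero. The germ of the covering has its image in $\mathbb R^k$, and its product with $\mathrm{id}_Q$ is a non-singular admissible germ on $X\times Q$. Therefore $X\times Q$ is a non-singular covering of $S^n$, and it can be taken simple if the given covering is simple. By [12], $X$ may be any closed oriented 4–manifold, while $Q$ may be any product of spheres.

Theorem 1 applies equally to germs which do not come from any covering known in advance.

**Corollary.** *Let $M$ be a closed connected oriented manifold of dimension $n\ge4$, and let $f\colon M\to S^4$ be a map such that $TM$ is stably isomorphic to $f^*\eta$, with $w_4(\eta)=0$. Let $D\times Q$ be the preimage of a small ball $D$ around a regular value, stably framed by trivializing $\eta$ over $D$. If this framing is induced by an embedding $D\times Q\subset S^n$, then $M$ is a non-singular covering of $S^n$.*

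In particular, the conclusion holds in every dimension for the linear sphere bundles over $S^4$ with connected fiber and $w_4=0$.

*Proof.* A non-orientable surface of genus 6 embeds in $D$ with any normal Euler number in $\{0,\pm4,\pm8,\pm12\}$ (cf [13]). A surface $F\subset D$ with Euler number $e$ and index $k$ contributes $\pm(k^2-1)e$ to $p_1(T_FS^4)$. For $e=\pm4$ and $k=2,3$ we get $\pm12$ and $\pm32$, which generate $4\mathbb Z$. Since $w_4(\eta)=0$, the number $p_1(\eta)$ is divisible by 4. So there is a disjoint union $F$ of such surfaces for which $\eta\oplus T_FS^4$ is stably trivial. Fix a stable trivialization.

The bundles $\nu^k$ have Euler numbers $\pm8$ or $\pm12$, so their disk bundles also embed disjointly in $D$. The stable trivialization induced by this embedding differs from the fixed one by an element of $[F,SO]=H^1(F;\mathbb Z_2)$. Rotations of the fibers realize the image of $H^1(F;\mathbb Z^w)$, where $\mathbb Z^w$ denotes the twisted integers. This image is the whole group, because $H^2(F;\mathbb Z^w)$ is torsion free. So we may assume that the two trivializations agree.

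The product of the resulting map with $\mathrm{id}_Q$, followed by the embedding of $D\times Q$, is a non-singular admissible germ along $F\times Q$. ∎

Our results have two limitations. The criterion in Theorem 1, unlike that in Theorem 2, still involves a codimension two embedding, and we have not reduced it to homotopy theory. Also, the number of sheets depends on the regular homotopy in Lemma 1, over which we have no control. In particular, we do not settle the question in [12] about four sheets in dimension 4, and the construction leaves the following one unanswered.

**Question.** *Is there a number $d(n)$ such that every $n$–manifold carrying a simple non-singular admissible germ is a simple non-singular covering of $S^n$ of degree at most $d(n)$?*

## References

[1] J W Alexander, *Note on Riemann spaces*, Bull. Amer. Math. Soc. 26 (1920) 370–372

[2] I Berstein, A L Edmonds, *The degree and branch set of a branched covering*, Invent. Math. 45 (1978) 213–220

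[3] N Brand, *Necessary conditions for the existence of branched coverings*, Invent. Math. 54 (1979) 1–10

[4] N Brand, *Classifying spaces for branched coverings*, Indiana Univ. Math. J. 29 (1980) 229–248

[5] Y Eliashberg, *On singularities of folding type*, Math. USSR Izv. 4 (1970) 1119–1134

[6] Y Eliashberg, N Mishachev, *Wrinkling of smooth mappings and its applications. I*, Invent. Math. 130 (1997) 345–369

[7] M Gromov, *Partial differential relations*, Springer 1986

[8] H M Hilden, *Every closed orientable 3–manifold is a 3–fold branched covering space of $S^3$*, Bull. Amer. Math. Soc. 80 (1974) 1243–1244

[9] H M Hilden, R D Little, *Cobordism of branched covering spaces*, Pacific J. Math. 87 (1980), no. 2

[10] M W Hirsch, *Immersions of manifolds*, Trans. Amer. Math. Soc. 93 (1959) 242–276

[11] U Hirsch, *Über offene Abbildungen auf die 3–Sphäre*, Math. Z. 140 (1974) 203–230

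[12] M Iori, R Piergallini, *4–manifolds as covers of the 4–sphere branched over non-singular surfaces*, Geom. Topol. 6 (2002) 393–401

[13] W S Massey, *Proof of a conjecture of Whitney*, Pacific J. Math. 31 (1969) 143–156

[14] J M Montesinos, *A representation of closed, orientable 3–manifolds as 3–fold branched coverings of $S^3$*, Bull. Amer. Math. Soc. 80 (1974) 845–846

[15] Cs Nagy, *Cobordism groups of simple branched coverings*, arXiv:1707.02450

[16] R Piergallini, *Four-manifolds as 4–fold branched covers of $S^4$*, Topology 34 (1995) 497–508

[17] S Smale, *The classification of immersions of spheres in Euclidean spaces*, Ann. of Math. 69 (1959) 327–344

[18] R E Stong, *Branched coverings. I, II*, Trans. Amer. Math. Soc. 276 (1983) 375–402, 403–407
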